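# Néron–Severi lattices over function fields and hyperbolicity of orthogonal modular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the degree of a non-isotrivial K3 or abelian surface of geometric Picard number one over $\mathbb C(t)$ is bounded by an absolute constant. More generally, we bound the discriminant of the Néron–Severi lattice of a non-isotrivial K3 surface, abelian surface or hyper-Kähler variety over the function field of a curve, polynomially in the genus. We assume here that the Galois group fixes this lattice and, in genus at least $2$, that the second cohomology is ramified somewhere. By the same method we prove the conjectures of Green–Griffiths and Lang for all but finitely many stable orthogonal modular varieties of each dimension, with an explicit exceptional locus. This applies to the moduli spaces of polarized K3 surfaces of large degree.

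## 1. Introduction

Over the complex numbers, every positive even integer is the degree of a K3 surface of Picard number one. Over smaller fields the situation should be very different. Shafarevich [Sha] conjectured that only finitely many lattices are geometric Néron–Severi lattices of K3 surfaces over number fields of bounded degree. Várilly-Alvarado [VA] conjectured a similar uniform bound for Brauer groups. We refer to [OSZ] for the relations among these conjectures and their analogues for abelian varieties.

We study these questions over the function field $K$ of a smooth projective complex curve. Let $X$ be a K3 surface, an abelian surface or a hyper-Kähler variety over $K$. The second integral cohomology of a general fibre is a lattice for the intersection form or the Beauville–Bogomolov form. We denote its rank by $b_2$ and its discriminant by $\delta$. We call $X$ *non-isotrivial* if the Hodge structure on this lattice is not locally constant on the curve.

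**Theorem 1.1** (= Theorem 6.1). *Let $K$ have genus $\gamma$, and let $X$ be non-isotrivial, of geometric Picard number $\rho$. Assume that $\operatorname{Gal}(\bar K/K)$ acts trivially on $\operatorname{NS}(X_{\bar K})$. If $\gamma\geq 2$, assume also that the local monodromy on $H^2$ is non-trivial at some place of $K$. Then*
$$|\operatorname{disc}\operatorname{NS}(X_{\bar K})|\leq C\,(\gamma+1)^{2(b_2-\rho)},$$
*where $C$ depends only on $b_2$ and $\delta$.*

The bound involves neither the height of $X$ nor the number of its singular fibres. The assumption on the Galois action is automatic when $\rho=1$, so we obtain the following.

**Corollary 1.2.** *There is an absolute constant $d_0$ with the following property. Over $\mathbb C(t)$, or over the function field of an elliptic curve, no non-isotrivial K3 or abelian surface has geometric Néron–Severi lattice $\langle 2d\rangle$ with $d\geq d_0$.*

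Under the hypotheses of Theorem 1.1 we also bound the Galois invariant part of the Brauer group of a K3 surface (Corollary 6.2). A further application is a polynomial bound for congruences between elliptic curves (Corollary 6.3). Bakker and Tsimerman [BT16] bounded prime congruences in terms of the gonality, by a different method. We do not obtain bounds in terms of the gonality. Nor do we treat a non-trivial Galois action on the Néron–Severi lattice, or everywhere unramified families in genus $\gamma\geq2$.

Corollary 1.2 is a statement about rational and elliptic curves on moduli spaces, and it has a much stronger form. Let $(L,q)$ be a lattice of signature $(2,n)$, with $n\geq1$ and discriminant $D$. Let $\mathcal F_L$ be the quotient of its period domain by the stable orthogonal group, and let $\overline{\mathcal F}_L$ be the Baily–Borel compactification. We define $\Sigma_L\subset\overline{\mathcal F}_L$ as the union of the boundary and of the finitely many Heegner divisors $x^\perp$ with
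$$x\in L,\quad 0<-q(x)\leq D^{1/(n+2)},\qquad\text{or}\qquad x\in L^\vee,\quad 0<-q(x)\leq D^{-1/(n+2)}.$$

**Theorem 1.3** (= Theorem 5.2). *If $D$ is sufficiently large in terms of $n$, then:*

*(a) every non-constant holomorphic map $\mathbb C\to\overline{\mathcal F}_L$ has image in $\Sigma_L$;*

*(b) every irreducible subvariety of positive dimension not contained in $\Sigma_L$ is of general type;*

*(c) the Hodge bundle has degree at most $4\gamma-4$ on every curve of geometric genus $\gamma$ not contained in $\Sigma_L$.*

For each $n$, this excludes only finitely many lattices. Thus the conjectures of Green–Griffiths and Lang hold for the moduli space of polarized K3 surfaces of degree $2d$ when $d$ is large. They also hold for the moduli space of $(1,d)$-polarized abelian surfaces, which is a finite cover of a threefold $\mathcal F_L$. Some Heegner divisors have to be removed: elliptic K3 surfaces with a section give a unirational divisor in every degree.

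The moduli space of K3 surfaces of degree $2d>122$ is of general type by Gritsenko, Hulek and Sankaran [GHS]. Ma [Ma] proved finiteness theorems for orthogonal modular varieties of large dimension which are not of general type. Hyperbolicity is known after passing to a sufficiently deep level structure, by Nadel [Nad], Hwang–To [HT] and Brunebarbe [Bru]. For Hilbert modular varieties, see [RT] and [BT18]. Finiteness results for the lattices occurring in fibrations of $K$-trivial varieties, where the degree of the Hodge bundle is bounded in advance, are proved in [EFGMS].

As in Nadel's work, we multiply the invariant metric by a function which vanishes to high order where the monodromy is non-trivial. We build this function from Kudla's Green functions [Kud], summed over $L$ and over $L^\vee$ after rescaling both lattices to covolume one. The two sums have opposite curvature, by the functional equation of the Kudla–Millson theta series [KM]. Modularity of this series is a standard tool for counting Noether–Lefschetz points on curves [MP]. What we add is that, for large $D$, any non-trivial local monodromy produces many short vectors in one of the two rescaled lattices.

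The short vectors are found in §2, and the function is constructed in §3. We estimate it near the punctures in §4. Theorem 1.3 is proved in §5, and Theorem 1.1 and its applications in §6.

### Notation and conventions

A lattice is integral and non-degenerate. We write $(x,y)$ for its bilinear form and $q(x)=(x,x)$, and we take discriminants in absolute value. We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\Delta$ is the unit disc.

In §§2–5 we fix integers $n,b\geq1$. The letters $c,c_0,c_1,\dots$ denote positive constants depending only on $n$ and $b$, and $c$ may change from line to line. "For $D$ large" means for $D$ larger than such a constant.

## 2. Short vectors

**2.1.** Let $L$ be a lattice of signature $(2,n)$, rank $r=n+2$ and discriminant $D$, and let $V=L\otimes\mathbb R$. Let $\mathbb D$ be a connected component of
$$\{[\sigma]\in\mathbb P(V_{\mathbb C})\mid(\sigma,\sigma)=0,\ (\sigma,\bar\sigma)>0\}.$$
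We work with the arithmetic group
$$\Gamma=\{g\in \mathrm O(L)\mid g\mathbb D=\mathbb D,\ \ b(g-1)L^\vee\subset L\}.$$
For $b=1$ this is the stable orthogonal group. We set $\mathcal F=\Gamma\backslash\mathbb D$.

For $z=[\sigma]\in\mathbb D$ and $x\in V$, define
$$R(x,z)=\frac{2|(x,\sigma)|^2}{(\sigma,\bar\sigma)},\qquad \|x\|_z^2=2R(x,z)-q(x).$$
The Euclidean norm $\|\cdot\|_z$ is obtained from $q$ by changing the sign on $\sigma^\perp\cap V$. For this norm, $q$ identifies $V$ isometrically with its dual, and $L$ has covolume $\sqrt D$. We put
$$a=D^{1/r},\qquad \Lambda=a^{-1/2}L,\qquad\Lambda^\vee=a^{1/2}L^\vee .$$
These two lattices are dual to each other, and both have covolume $1$ at every point of $\mathbb D$.

Let $\mathcal S$ be the set of $x\in\Lambda\cup\Lambda^\vee$ with $-1\leq q(x)<0$. It consists of finitely many $\Gamma$-orbits. Hence the union of the divisors $x^\perp\subset\mathbb D$, for $x\in\mathcal S$, maps onto a closed algebraic subset $Z\subsetneq\mathcal F$. We let $\Sigma$ be the union of $Z$ and the boundary of $\overline{\mathcal F}$.

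**2.2.** By Blichfeldt's principle, a lattice of rank at most $r$ and covolume $v$ in a Euclidean space has at least $c/v$ vectors of norm at most $1$. We will apply this to sublattices determined by elements of $\Gamma$.

**Lemma 2.3.** *Let $g\in\Gamma$, and let $W=(g-1)V$ have dimension $w$. For every $z\in\mathbb D$,*
$$\operatorname{covol}_z(\Lambda\cap W)=\operatorname{covol}_z(\Lambda^\vee\cap W^\perp)\leq\Big(\frac{b\,\|g-1\|_z}{a}\Big)^{w/2}.$$
*Here $\|g-1\|_z$ is the operator norm, and the zero lattice has covolume $1$.*

*Proof.* Let $v=\operatorname{covol}_z(\Lambda\cap W)$. The form $q$ identifies $V/W^\perp$ isometrically with the dual of $W$. It identifies the image of $\Lambda^\vee$ with the dual of $\Lambda\cap W$, so this image has covolume $1/v$. Since $\Lambda^\vee$ has covolume $1$, the equality follows.

The kernel of $g-1$ is $W^\perp$, and $a^{-1}b(g-1)$ maps $\Lambda^\vee$ into $\Lambda\cap W$. It therefore embeds a lattice of covolume $1/v$ in a lattice of covolume $v$. Taking determinants gives $v^2\leq(b\|g-1\|_z/a)^w$. ∎

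**Lemma 2.4.** *Let $D$ be large, and let $g\neq1$ be an element of $\Gamma$ fixing $z=[\sigma]$. Then at least $c\,a^{1/2}$ elements of $\mathcal S$ are orthogonal to $\sigma$. They can be chosen in a way that depends only on $g$ and on its eigenvalue on $\sigma$. In particular, $\Gamma$ acts freely on the preimage of $\mathcal F\setminus Z$.*

*Proof.* The element $g$ preserves $\|\cdot\|_z$, so $\|g-1\|_z\leq2$. If $g\sigma=\sigma$, we set $M=\Lambda\cap W$. Otherwise $\sigma\in W_{\mathbb C}$, and we set $M=\Lambda^\vee\cap W^\perp$.

In both cases $M$ is orthogonal to $\sigma$, so $\|x\|_z^2=-q(x)$ on $M$. Since $w\geq1$, Lemma 2.3 shows that $M$ has covolume at most $(2b/a)^{1/2}$. We take the non-zero vectors of $M$ of norm at most $1$, and count them by 2.2. ∎

## 3. A sum of Green functions

**3.1.** The form $\omega=-dd^c\log(\sigma,\bar\sigma)$ is an invariant Kähler form on $\mathbb D$. It is the curvature of the Hodge bundle. For $n=1$ it equals $dx\wedge dy/2\pi y^2$ on the upper half-plane. We use the following standard facts.

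(i) The bisectional curvature of $\omega$ is non-positive, and its holomorphic sectional curvature is at most that of the case $n=1$. Thus, on a $k$-dimensional immersed submanifold, the density $\varrho$ of $\omega^k$ in holomorphic coordinates satisfies $dd^c\log\varrho\geq\omega$. For $k=1$ this holds, in the sense of currents, for every non-constant holomorphic map.

(ii) By the Schwarz lemma, the pull-back of $\omega$ to the upper half-plane under a holomorphic map is at most $dx\wedge dy/2\pi y^2$.

(iii) We have $\|x\|_{z'}\leq e^{c\,\operatorname{dist}(z,z')}\|x\|_z$.

(iv) A holomorphic map $\Delta^*\times\Delta^{k-1}\to\mathbb D$ extends to $\Delta^k$.

**3.2.** Let $E_1(u)=\int_u^\infty e^{-s}\,ds/s$. For $x\in V\setminus\{0\}$, Kudla's Green function on $\mathbb D$ is
$$\xi(x,z)=e^{\pi q(x)}E_1\big(2\pi R(x,z)\big)>0 .$$
Consider a non-zero tangent vector at $z$, represented by a curve $\sigma(t)$. Set
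$$\nabla\sigma=\sigma'-\frac{(\sigma',\bar\sigma)}{(\sigma,\bar\sigma)}\,\sigma,\qquad v=\frac{\nabla\sigma}{\|\nabla\sigma\|_z}.$$
Then $v$ is a unit vector orthogonal to $\sigma$ and $\bar\sigma$. For $x\in V$, let $\Phi(x)$ be the smooth $(1,1)$-form on $\mathbb D$ whose value in this direction is
$$\big(4\pi|(x,v)|^2-1\big)\,e^{-\pi\|x\|_z^2}\ \omega .$$
Up to normalization, this is the form of Kudla and Millson. The next lemma is well known. We include the proof, since the signs are essential.

**Lemma 3.3.**

*(a) For $x\neq0$ we have $dd^c\xi(x)=\Phi(x)-e^{\pi q(x)}[x^\perp]$.*

*(b) We have $\sum_{x\in\Lambda}\Phi(x)+\sum_{x\in\Lambda^\vee}\Phi(x)=0$.*

*Proof.* (a) Along the curve $\sigma(t)$, we have
$$\omega=\frac{i}{2\pi}\,\frac{\|\nabla\sigma\|^2}{(\sigma,\bar\sigma)}\,dt\wedge d\bar t,\qquad\partial\log R=\frac{(x,\nabla\sigma)}{(x,\sigma)}\,dt .$$
Hence $R\cdot\frac{i}{2\pi}\partial\log R\wedge\bar\partial\log R=2|(x,v)|^2\omega$. Moreover $dd^c\log R=\omega+[x^\perp]$.

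As a function of $\log R$, the function $E_1(2\pi R)$ has first derivative $-e^{-2\pi R}$ and second derivative $2\pi Re^{-2\pi R}$. The chain rule gives (a).

(b) Fix $z$ and $v=v_1+iv_2$. Since $\|v_1\|^2+\|v_2\|^2=1$, the coefficient of $\omega$ in $\Phi(x)$ is
$$\sum_{j=1,2}\big(4\pi(x,v_j)^2-\|v_j\|^2\big)\,e^{-\pi\|x\|_z^2}.$$
The function $(4\pi s^2-1)e^{-\pi s^2}$ is an eigenfunction of the Fourier transform with eigenvalue $-1$. The same therefore holds for the displayed function and the Euclidean Fourier transform.

This function is invariant under the change of sign on $\sigma^\perp\cap V$, so we may equally use the Fourier transform defined by $q$. Now (b) is the Poisson summation formula for the lattice $\Lambda$, which has covolume $1$. ∎

**3.4.** Let $U$ be a smooth connected quasi-projective variety. A *period map* on $U$ is a holomorphic map $\tilde U\to\mathbb D$ from the universal cover, equivariant for a homomorphism $\pi_1(U)\to\Gamma$. We call it *admissible* if it is non-constant and its image is not contained in $x^\perp$ for any $x\in\mathcal S$.

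Fix an admissible period map. Let $N\subset V$ be the subspace of vectors orthogonal to all points of its image. It is negative definite and invariant under monodromy, and $N\cap\mathcal S=\emptyset$. It need not be defined over $\mathbb Q$.

**Lemma 3.5.** *The subspace $N$ is defined over a number field.*

*Proof.* By [Del, 1.12–1.13], the monodromy representation is semisimple and its isotypic components underlie variations of Hodge structure. Moreover, the variation on an irreducible complex summand is unique up to a shift of the Hodge types.

Let $N'\subset V$ be the sum of the isotypic components on which the monodromy has relatively compact image. It is defined over a number field, and it contains $N$ because $N$ is definite. By the uniqueness just recalled, the Hodge structure on $N'$ is locally constant. The period map is not constant, so $N'$ has no part of type $(2,0)$. Hence $N'\subset N$. ∎

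**Proposition 3.6.** *There is an integer $\kappa\geq1$, depending only on $n$, such that for every admissible period map the series*
$$G=-\sum_{x\in\Lambda\setminus N}\xi(x)-\sum_{x\in\Lambda^\vee\setminus N}\xi(x)$$
*defines a quasi-plurisubharmonic function on $U$ with*
$$G\leq0,\qquad dd^cG\geq-\kappa\,\omega .$$

*Proof.* We first prove convergence. Fix a relatively compact coordinate ball $B\subset\tilde U$, a holomorphic lift $\sigma$ of the period map near $\bar B$, and a norm on $V$. As $x$ runs through the unit sphere of $V/N$, the functions $(x,\sigma)$ form a compact family of non-zero holomorphic functions. Hence the functions $\log|(x,\sigma)|$ are bounded in $L^1(B)$.

By Lemma 3.5 and Liouville's inequality, the distance from $N$ of a vector $x\in(\Lambda\cup\Lambda^\vee)\setminus N$ is at least a fixed negative power of $2+\|x\|$. The inequality $E_1(u)\leq e^{-u}\log(1+1/u)$ gives
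$$\xi(x,z)\leq e^{-\pi\|x\|_z^2}\log\Big(1+\frac1{2\pi R(x,z)}\Big).$$
It follows that $\int_B\xi(x)$ has Gaussian decay in $x$. The series therefore converges in $L^1_{\mathrm{loc}}$.

The partial sums decrease. By Lemma 3.3(a), their Levi forms are locally bounded below by a fixed smooth form. Hence $G$ is quasi-plurisubharmonic. It is invariant under monodromy, and so descends to $U$.

For $x\in N$, the pull-back of $\Phi(x)$ is $-e^{\pi q(x)}\omega$. By Lemma 3.3,
$$dd^cG\geq-\sum_{x\in\Lambda\setminus N}\Phi(x)-\sum_{x\in\Lambda^\vee\setminus N}\Phi(x)=-\Big(\sum_{x\in\Lambda\cap N}e^{\pi q(x)}+\sum_{x\in\Lambda^\vee\cap N}e^{\pi q(x)}\Big)\,\omega .$$
Since $N\cap\mathcal S=\emptyset$, the definite lattices $\Lambda\cap N$ and $\Lambda^\vee\cap N$ have minimum greater than $1$. Their rank is at most $n$. By a packing argument, the two last sums are bounded in terms of $n$. ∎

## 4. Local monodromy

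The constant $\kappa$ does not depend on $L$. We now show that the poles of $G$ at the punctures grow with $D$.

**Proposition 4.1.** *Let $D$ be large, and fix an admissible period map on $U$. Let $\Delta^*\times\Delta^{k-1}$ be an open subset of $U$, with first coordinate $t$, on which the monodromy $T$ is not trivial. Then, locally along $t=0$,*
$$G\leq\nu\log|t|^2+O(1),\qquad\text{where }\ \nu=\lfloor c_0\,D^{1/2r}\rfloor .$$

*Proof.* Write $t=e^{2\pi i\tau}$ and $y=\operatorname{Im}\tau$, and let $z$ be the period point. By 3.1(ii), the distance from $z$ to $T^jz$ is at most $cj/y$. By 3.1(iii), the singular values of $T^j$ for the norm $\|\cdot\|_z$ have the form $e^{\mu_i}$, with $|\mu_i|\leq cj/y$.

Letting $y\to\infty$, we see that the eigenvalues of $T$ have modulus $1$. They are therefore roots of unity. Hence $u=T^\ell$ is unipotent for some positive integer $\ell$ depending only on $n$. We distinguish two cases.

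*Assume that $u\neq1$.* The matrix of $u$ is upper triangular in some orthonormal basis. Since $\sum_i\mu_i=0$, we obtain for $y\geq1$
$$\|u-1\|^2_{\mathrm{HS}}=\|u\|^2_{\mathrm{HS}}-r=\sum_i(e^{2\mu_i}-1)\leq c\,y^{-2},$$
where $\|\cdot\|_{\mathrm{HS}}$ is the Hilbert–Schmidt norm.

An isometry which differs from the identity by a map of rank one is a reflection. Hence $W=(u-1)V$ has dimension at least $2$. By Lemma 2.3, for $y$ large we have
$$\operatorname{covol}_z(\Lambda\cap W)\leq\frac{c}{ay}.$$
So $\Lambda$ contains at least $c\,ay-1$ non-zero vectors $x$ with $\|x\|_z\leq1$.

None of these vectors lies in $N$, for otherwise it would belong to $\mathcal S$. Each of them satisfies $q(x)\geq-1$ and $R(x,z)\leq1$, so $\xi(x,z)\geq e^{-\pi}E_1(2\pi)$. All terms of $-G$ are positive, and $\log|t|^2=-4\pi y$. We conclude that
$$G\leq c_1\,a\log|t|^2+O(1).$$

*Assume that $u=1$.* The period map is then a single-valued function of $t^{1/\ell}$ and of the other coordinates. By 3.1(iv) it extends across $t=0$. The points of $\mathbb D$ obtained for $t=0$ are fixed by $T$, all with the same eigenvalue. By Lemma 2.4, at least $c\,a^{1/2}$ vectors $x\in\mathcal S$ are orthogonal to all these points.

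These vectors do not lie in $N$, and each satisfies $R(x,z)=O(|t|^{2/\ell})$. Since $E_1(s)=-\log s+O(1)$ as $s\to0$, each of them gives
$$\xi(x,z)\geq-\frac{e^{-\pi}}{\ell}\log|t|^2-O(1).$$
Therefore
$$G\leq c_2\,a^{1/2}\log|t|^2+O(1).$$

As $a^{1/2}=D^{1/2r}$, the proposition follows in both cases. ∎

## 5. Hyperbolicity

From now on, $D$ is so large that Lemma 2.4 and Proposition 4.1 apply and
$$\nu\geq2(\kappa+1).$$

**Proposition 5.1.** *Let $C$ be a smooth projective curve of genus $\gamma$, with an admissible period map on a Zariski open subset. Let $s$ be the number of points of $C$ with non-trivial local monodromy. Then*
$$\nu\,s\leq\kappa\int_C\omega\qquad\text{and}\qquad0<\int_C\omega\leq4\gamma-4 .$$

*Proof.* By 3.1(iv), we may assume that the period map is defined on the complement $U$ of these $s$ points. It is not constant, so $U$ is hyperbolic. By 3.1(ii) and the Gauss–Bonnet formula, we obtain Arakelov's inequality
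$$0<\int_C\omega\leq2\gamma-2+s.\tag{5.1}$$

We regard $\omega$ as a finite positive measure on $C$. Near a puncture, write $\omega=dd^c\psi$ with $\psi$ subharmonic. The function $G+\kappa\psi$ is subharmonic on the punctured disc, and it is bounded above by $\nu\log|t|^2+O(1)$. It therefore extends to a subharmonic function with Lelong number at least $\nu$ at the puncture.

Thus $dd^cG+\kappa\omega$ is a positive measure on $C$, with mass at least $\nu$ at each puncture. Its total mass is $\kappa\int_C\omega$, which proves the first inequality. In particular $s\leq\frac12\int_C\omega$, and (5.1) gives the second. ∎

**Theorem 5.2.** *For $D$ large, the following hold.*

*(a) Every non-constant holomorphic map $f\colon\mathbb C\to\overline{\mathcal F}$ has image in $\Sigma$.*

*(b) Every irreducible subvariety $Y\subset\overline{\mathcal F}$ of positive dimension not contained in $\Sigma$ is of general type.*

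*(c) If such a $Y$ is a curve of geometric genus $\gamma$, then $\int_Y\omega\leq4\gamma-4$.*

*Proof.* Let $Y$ be as in (b), of dimension $k$. Choose a resolution $\tilde Y\to Y$ and a simple normal crossing divisor $E\subset\tilde Y$ such that $U=\tilde Y\setminus E$ maps isomorphically onto an open subset of $Y\setminus\Sigma$. By Lemma 2.4, the inclusion $U\to\mathcal F\setminus Z$ defines an admissible period map, and this map is an immersion. Part (c) now follows from Proposition 5.1.

*An auxiliary function.* The polar set of $G$ need not be algebraic, so we first replace $G$ by a function with algebraic singularities. Let $E'\subset E$ be the union of the components with non-trivial local monodromy.

The Hodge bundle extends to an ample $\mathbb Q$-line bundle on $\overline{\mathcal F}$ [BB]. Let $\lambda$ be its pull-back to $\tilde Y$, which is big. Its metric has logarithmic singularities [Mum]. This means that, if $E$ is locally given by $t_1\cdots t_j=0$, the norm of a local generator is bounded above and below by powers of $-\log|t_1\cdots t_j|$.

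Multiply the $\kappa$-th power of this metric by $e^{-G}$. By Proposition 3.6, the resulting metric on $\kappa\lambda$ has plurisubharmonic local weights on $U$. As $G\leq0$, these weights extend across $E$. By Proposition 4.1, they have Lelong number at least $\nu$ along each component of $E'$. Hence $\kappa\lambda-\nu E'$ is pseudo-effective.

It follows that $(\kappa+1)\lambda-\nu E'-\varepsilon E$ is big for some rational $\varepsilon>0$. For a suitable $m\geq1$, there is then a non-zero section $\phi$ of $m(\kappa+1)\lambda$ vanishing on $m(\nu E'+\varepsilon E)$. After scaling $\phi$, the function $H=\frac1m\log\|\phi\|^2$ satisfies
$$H\leq0,\qquad dd^cH\geq-(\kappa+1)\,\omega\quad\text{on }U.$$
Moreover, $H\leq\nu\log|t|^2+O(1)$ near every point of a component $\{t=0\}$ of $E'$. We set $\chi=e^{H/(2\kappa+2)}$. Then
$$\chi\leq1,\qquad dd^c\log\chi\geq-\tfrac12\,\omega,\qquad\chi=O(|t|^2)\ \text{ along each component of }E'.\tag{5.2}$$

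*Proof of (b).* Consider the singular volume form $\chi\,\omega^k$ on $U$, and let $\varrho$ be its density in local coordinates on $\tilde Y$. By 3.1(i) and (5.2), we have $dd^c\log\varrho\geq\frac12\omega$ on $U$.

We claim that $\varrho$ is bounded near every smooth point of $E$. Outside $E'$ this holds because the period map extends, by 3.1(iv). Along $E'$, we apply 3.1(ii) to the coordinate discs. By Hadamard's inequality, the density of $\omega^k$ is then $O(|t|^{-2})$, and (5.2) proves the claim.

Hence $\log\varrho$ extends plurisubharmonically across the smooth part of $E$. It then extends across the singular part, which has codimension at least $2$. We obtain a singular metric on $K_{\tilde Y}$ whose curvature current is positive on $\tilde Y$ and dominates a Kähler form on $U$. By Boucksom's criterion [Bou, Theorem 1.2], $K_{\tilde Y}$ is big.

*Proof of (a).* Suppose that $f(\mathbb C)\not\subset\Sigma$. We take for $Y$ the Zariski closure of $f(\mathbb C)$, and lift $f$ to $\tilde Y$. Since $f$ has Zariski dense image, the form $\mu=f^*(\chi\,\omega)$ is not identically zero. Let $\varrho$ be its density. Outside the discrete set $f^{-1}(E)$, 3.1(i) and (5.2) give
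$$dd^c\log\varrho\geq\tfrac12f^*\omega\geq\tfrac12\,\mu .$$

Let $p\in f^{-1}(E)$. If $f(p)\in E'$, then $\varrho$ is bounded near $p$, by 3.1(ii) and (5.2). If $f(p)\notin E'$, the monodromy near $f(p)$ is trivial. The period map then extends across $p$, and $\varrho$ is again bounded.

So $\log\varrho$ is subharmonic on $\mathbb C$, and the inequality $dd^c\log\varrho\geq\frac12\mu$ holds everywhere. By the Ahlfors–Schwarz lemma for singular metrics [Dem, Lemma 3.2], $\mu$ is at most a fixed multiple of the Poincaré metric of any disc in $\mathbb C$. Letting the radius tend to infinity, we obtain $\mu=0$, a contradiction. ∎

Theorem 1.3 is the case $b=1$.

## 6. Varieties over function fields

Let $K$ be the function field of a smooth projective complex curve $C$ of genus $\gamma$. We keep the notation of the introduction.

**Theorem 6.1.** *Let $X$ be a non-isotrivial K3 surface, abelian surface or hyper-Kähler variety over $K$, with trivial Galois action on $\operatorname{NS}(X_{\bar K})$. Assume that $\gamma\leq1$, or that some local monodromy on $H^2$ is non-trivial. Then*
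$$|\operatorname{disc}\operatorname{NS}(X_{\bar K})|\leq C(b_2,\delta)\,(\gamma+1)^{2(b_2-\rho)}.$$

*Proof.* Spread $X$ out over a Zariski open subset $U\subset C$. Let $M$ be the second integral cohomology of a very general fibre. The Néron–Severi lattice of that fibre is $\operatorname{NS}=\operatorname{NS}(X_{\bar K})$. Let $L\subset M$ be its orthogonal complement.

The lattice $L$ has signature $(2,n)$ and rank $r=b_2-\rho$. Since $X$ is not isotrivial, the period map of $L$ is not constant, and so $n\geq1$. No non-zero vector of $L$ is of type $(1,1)$ on the very general fibre. Hence the period map is not contained in any Heegner divisor.

Let $g$ be a monodromy operator. It acts trivially on $\operatorname{NS}$, so $(g-1)M\subset L$. Every $x\in L^\vee$ is the orthogonal projection of an element of $M^\vee$, and $\delta M^\vee\subset M$. Therefore $\delta(g-1)x\in L$. Thus the monodromy lies in the group $\Gamma$ of 2.1 with $b=\delta$, and the period map is admissible.

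Let $D$ be the discriminant of $L$. Either $D$ is bounded in terms of $n$ and $\delta$, or Proposition 5.1 applies. In the second case $\gamma\geq2$. Then $s\geq1$ by assumption, and
$$\lfloor c_0D^{1/2r}\rfloor\leq\kappa\int_C\omega\leq4\kappa(\gamma-1).$$
In both cases $D\leq c\,(\gamma+1)^{2r}$. Finally, $|\operatorname{disc}\operatorname{NS}|\leq\delta D$. ∎

There are finitely many lattices of given rank and bounded discriminant. So, for fixed $\gamma$, $b_2$ and $\delta$, only finitely many Néron–Severi lattices occur in the theorem. When $\rho=1$ the Galois group fixes the ample generator, and Corollary 1.2 follows.

**Corollary 6.2.** *Let $X$ be a K3 surface over $K$ satisfying the hypotheses of Theorem 6.1. Then the order of $\operatorname{Br}(X_{\bar K})^{\operatorname{Gal}(\bar K/K)}$ is bounded in terms of $\gamma$.*

*Proof.* We keep the notation of the previous proof. Here $\delta=1$, and $D$ is bounded in terms of $\gamma$. We have $\operatorname{Br}(X_{\bar K})=\operatorname{Hom}(L,\mathbb Q/\mathbb Z)$, so it suffices to bound the order $m$ of a monodromy invariant element $\alpha$.

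Write $\alpha=(\beta,\cdot)$ with $\beta\in L\otimes\mathbb Q$, and let $L_\alpha=\ker\alpha$. This lattice is preserved by the monodromy. It has discriminant $m^2D$, and $L_\alpha^\vee=L^\vee+\mathbb Z\beta$.

Let $g$ be a monodromy operator. The invariance of $\alpha$ means that $(g^{\pm1}-1)\beta\in L^\vee$. For $x\in L^\vee$ we have $(g-1)x\in L$ and
$$\big(\beta,(g-1)x\big)=\big((g^{-1}-1)\beta,x\big)\in D^{-1}\mathbb Z .$$
Hence $D(g-1)x\in L_\alpha$.

For $\eta=(g-1)\beta$, the equality $q(\beta+\eta)=q(\beta)$ gives $2(\beta,\eta)=-q(\eta)\in D^{-1}\mathbb Z$. Hence $2D\eta\in L_\alpha$.

The monodromy thus lies in the group $\Gamma$ attached to the lattice $L_\alpha$ and to $b=2D$. As before, Proposition 5.1 bounds $m^2D$ in terms of $\gamma$ and $D$. ∎

**Corollary 6.3.** *Let $E$ and $E'$ be elliptic curves over $K$ which are not isogenous over $\bar K$, with $E$ non-isotrivial. If $E[m]\cong E'[m]$ over $K$, then $m\leq C(\gamma+1)^4$ for an absolute constant $C$.*

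*Proof.* Let $A$ be the quotient of $E\times E'$ by the graph of the isomorphism. The curves $E$ and $E'$ embed in $A$. Their classes $e$ and $e'$ are primitive and isotropic, they span $\operatorname{NS}(A_{\bar K})\otimes\mathbb Q$, and $(e,e')=m^2$. In particular, the Galois action on $\operatorname{NS}(A_{\bar K})$ is trivial.

At a pole of $j(E)$, the local monodromy on $H^1(E)\otimes H^1(E')$ has infinite order. Theorem 6.1 therefore applies, with $b_2-\rho=4$.

Complete $e$ to a basis $e,f$ of $\operatorname{NS}(A_{\bar K})$, and let $k=(e,f)$. The discriminant is $k^2$. The integral isotropic vector $kf-\frac12q(f)e$ is a multiple of $e'$, and its product with $e$ is $k^2$. Hence $m^2\leq k^2\leq C(\gamma+1)^8$. ∎
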